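\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\med}{\operatorname{med}}

\begin{document}

\title{Topology and the Sharp Lifespan of a Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Ricci flow on a closed $n$-manifold with initial scalar curvature at least $R_0>0$ exists for time at most $n/(2R_0)$. We prove that the bound improves to $(n-k)/(2R_0)$ when the topology provides $k$ large directions, for instance when $k$ rational classes of degree one have nonzero cup product. Equality holds exactly for quotients of an Einstein manifold times $\R^k$. No Ricci curvature, noncollapsing, spin or dimension hypothesis is needed. The case $k=1$ is a sharp Myers theorem for the Ricci flow. The case $k=n$ gives a Ricci flow proof of the Geroch conjecture, and hence of the positive mass inequality, in all dimensions. These results follow from a width inequality for conjugate heat kernels, whose proof replaces minimal hypersurface descent by Gaussian isoperimetry and a fixed point theorem.
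\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Positive scalar curvature limits the lifespan of a Ricci flow. If $(M^n,g_t)_{t\in[0,T)}$ is a closed Ricci flow, the maximum principle gives $2T\min R_{g_0}\le n$ \cite{Ham82}. Perelman \cite[Section~1]{Per02} strengthened this to
\begin{equation}\label{eq:perelman}
2T\lambda(g_0)\le n.
\end{equation}
Here $\lambda(g_0)\ge\min R_{g_0}$ is the bottom of the spectrum of $-4\Delta+R$. Equivalently,
\[
\lambda(g_0)=\inf_p\cF(p),\qquad
\cF(p)=\int_M\Bigl(\frac{|\nabla p|^2}{p}+Rp\Bigr)\,dg_0,
\]
where $p$ ranges over probability densities with $\sqrt p\in H^1$.

Positive Einstein metrics attain equality in \eqref{eq:perelman}. The product of a positive Einstein manifold with a flat $k$-torus has $2T\lambda=n-k$, since $k$ of its directions do not shrink. A general metric on the same product has no flat directions, and the maximum principle gives only \eqref{eq:perelman}. We show that the topology alone forces the loss of $k$.

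\begin{theorem}\label{thm:lifespan}
Let $(M^n,g_t)_{t\in[0,T)}$, $T<\infty$, be a Ricci flow on a closed connected manifold, and let $k\ge1$. Assume one of the following.
\begin{enumerate}
\item[(a)] $k=1$ and $\pi_1(M)$ is infinite.
\item[(b)] $k=2$ and $\pi_1(M)$ is not virtually free.
\item[(c)] Some continuous map from $M$ to a closed oriented manifold of nonpositive sectional curvature is nonzero on $H_k(\,\cdot\,;\mathbb Q)$.
\end{enumerate}
Then
\begin{equation}\label{eq:lifespan}
2T\lambda(g_0)\le n-k .
\end{equation}
Equality holds if and only if the universal cover of $(M,g_0)$ is isometric to $\Sigma^{n-k}\times\R^k$, where $\Sigma$ is closed and $\Ric_\Sigma=g_\Sigma/(2T)$.
\end{theorem}

Taking a torus as target, we see that (c) holds whenever $k$ classes in $H^1(M;\mathbb Q)$ have nonzero product. In particular, among all metrics on $S^{n-k}\times\mathbb T^k$, $n-k\ge2$, with a given positive lower bound on scalar curvature, the standard product has the longest lifespan. Part (a) is a Myers theorem: if $2T\min R_{g_0}>n-1$, then $\pi_1(M)$ is finite. When $k=n$ the time drops out of \eqref{eq:lifespan}, and we recover the fact that $\mathbb T^n\#M'$ carries no metric of positive scalar curvature.

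Theorem~\ref{thm:lifespan} comes from a quantitative statement. Let $(M^n,g_t)_{t\in[0,T]}$ be a connected, complete Ricci flow of bounded geometry, such as a covering of a closed flow. Write
\[
K_x(y)=K(x,T;y,0),\qquad d\nu_x=K_x\,dg_0,
\]
for the conjugate heat kernel based at $(x,T)$ and evaluated at time $0$.

Let $X$ be a compact space. Pairs $(X_i^-,X_i^+)$, $1\le i\le k$, of closed subsets of $X$ form an \emph{essential family} if every continuous map $v:X\to\R^k$ with $\pm v_i>0$ on $X_i^\pm$ for all $i$ has a zero. By the Poincar\'e--Miranda theorem, the opposite faces of a $k$-cube form an essential family. The same is then true of their images in any continuous image of the cube.

\begin{theorem}\label{thm:width}
Let $(X_i^-,X_i^+)_{i=1}^k$ be an essential family in a compact set $X\subset M$. Let $A_i^\pm\subset M$ be Borel sets such that
\[
\nu_x(A_i^\pm)\ge\tfrac12\quad\text{for all }x\in X_i^\pm,
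\qquad
d_i:=d_{g_0}(A_i^-,A_i^+)>0 .
\]
Then
\begin{equation}\label{eq:width-F}
\sup_{x\in X}\cF(K_x)\ge\lambda(g_0)+\frac{k}{2T}-\sum_{i=1}^k\frac{4\pi^2}{d_i^2+4\pi^2T}.
\end{equation}
Consequently,
\begin{equation}\label{eq:width}
\lambda(g_0)\le\frac{n-k}{2T}+\sum_{i=1}^k\frac{4\pi^2}{d_i^2+4\pi^2T}.
\end{equation}
\end{theorem}

The proof uses two properties of the Ricci flow. One is Perelman's inequality $\cF(K_x)\le n/(2T)$. The other is the sharp Gaussian isoperimetric inequality for $\nu_x$, proved by Koirala \cite{Koi26}. It implies that
\[
\int G^2\,d\nu_x\le2T\int|\nabla G|^2\,d\nu_x
\]
whenever $G$ has median zero.

We test $\lambda$ on a mixture of the kernels $K_x$ indexed by labels $a=(a_1,\dots,a_k)$. Mixing lowers $\cF$ by a Fisher information, which is a sum of $k$ terms, one for each $a_i$. The $i$-th term controls the Dirichlet energy of an explicit function of nearly unit variance, the Gaussian rank of $a_i$. A fixed point theorem places the base points so that all these functions, suitably modified near $A_i^\pm$, have median zero. Each of the $k$ terms is then at least $1/(2T)$, up to the error in \eqref{eq:width-F}.

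Topological bounds on the extinction time are known in dimension three, where they come from minimal surfaces and the Gauss--Bonnet theorem \cite{Per03,CM05}. Bamler and Maximo \cite{BM17} studied flows of almost maximal lifespan under a positive curvature hypothesis, and an estimate for necks with mean convex boundary appears in \cite[Lemma~3.1]{CRM26}. To my knowledge, \eqref{eq:lifespan} is new for all $1\le k\le n-2$, including $n=3$. A static counterpart is the obstruction of Brendle, Hirsch and Johne \cite{BHJ24} to positive intermediate curvature in dimensions at most seven.

The conclusions for $k=n$ are known. They are due to Schoen and Yau \cite{SY79} for $n\le7$ and to Gromov and Lawson \cite{GL83} for spin manifolds. The general case has been treated by descent through singular hypersurfaces \cite{SY17,BHH26,BW26,BZ26}, and stronger width bounds are proved in \cite{Ope26}. Li \cite{Li18} proved the three-dimensional positive mass theorem using Ricci flow with surgery. For $k=n$, our argument needs the flow only for an arbitrarily short time, and it uses neither spinors nor geometric measure theory.

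Several ingredients are borrowed. Gaussianizing one coordinate at a time is the Knothe--Rosenblatt construction \cite{Kno57,Ros52}, which we combine with a chain rule as Talagrand \cite{Tal96} did. The successive labels play the role of a Schoen--Yau slicing, and the modification near $A_i^\pm$ is modelled on Gromov's $\mu$-bubbles \cite{Gro23}. The fixed point argument is the usual one for mixed equilibria of games \cite{Fan52,Gli52}.

Section~\ref{sec:kernel} collects the heat kernel estimates, and Section~\ref{sec:ranks} introduces Gaussian ranks. Theorem~\ref{thm:width} is proved in Section~\ref{sec:balance}. We deduce \eqref{eq:lifespan} and the scalar curvature consequences in Section~\ref{sec:topology}, and treat equality in Section~\ref{sec:rigidity}.

\section{Conjugate heat kernels and a median Poincar\'e inequality}\label{sec:kernel}

In Sections~\ref{sec:kernel}--\ref{sec:balance}, the flow is as in Theorem~\ref{thm:width}. Gradients and distances refer to $g_0$ unless a time is indicated. Let $\Phi$ be the standard Gaussian distribution function and $I=\Phi'\circ\Phi^{-1}$ the Gaussian isoperimetric profile. Thus
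\[
I'=-\Phi^{-1},\qquad II''=-1,\qquad(\Phi^{-1})'=1/I.
\]

The function $K_x(y)$ is smooth and positive, and $\int K_x\,dg_0=1$. By Scheff\'e's lemma, $x\mapsto K_x$ is continuous into $L^1$. Put $K=K(x,T;\cdot,t)$. Perelman's monotonicity formula gives
\begin{equation}\label{eq:F-identity}
\frac n{2T}-\cF(K_x)=\frac2{T^2}\int_0^T(T-t)^2\int_M\Bigl|\Ric-\nabla^2\log K-\frac{g_t}{2(T-t)}\Bigr|^2K\,dg_t\,dt\ge0 .
\end{equation}
Indeed, the left-hand side is $(\mathcal N-\mathcal W)/T$, where $\mathcal N$ and $\mathcal W$ are the pointed Nash and Perelman entropies, and \eqref{eq:F-identity} follows by subtracting their integral formulas in \cite[Section~2.2]{HN14}. For noncompact flows see also \cite{CMZ21}.

The Gaussian isoperimetric inequality of \cite{Koi26} states that
\begin{equation}\label{eq:GI}
\operatorname{Per}_{\nu_x}(E)\ge(2T)^{-1/2}I(\nu_x(E)).
\end{equation}
It is stated there for closed flows. We need it for bounded sets in a flow of bounded geometry, where the same proof applies. Let $u$ solve the heat equation with values in $[\varepsilon,1-\varepsilon]$ and with smooth initial data that are constant outside a compact set. The local computation in \cite[Section~2]{Koi26} shows that
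\[
\sqrt{I(u)^2+2(T-t)|\nabla u|_{g_t}^2}
\]
is a subsolution of the heat equation. It is bounded, so the maximum principle gives Bobkov's inequality for $\nu_x$. Approximating indicator functions gives \eqref{eq:GI}.

Together with the coarea formula, \eqref{eq:GI} yields the Gaussian P\'olya--Szeg\H{o} inequality \cite[Section~7]{Koi26}. Namely, let $h\ge0$ be Lipschitz with compact support, and let $h^\circ$ be the nonincreasing function on $\R$ whose law under $\gamma=N(0,2T)$ is the law of $h$ under $\nu_x$. Then $h^\circ\in H^1(\gamma)$ and
\begin{equation}\label{eq:PS}
\int_\R|(h^\circ)'|^2\,d\gamma\le\int_M|\nabla h|^2\,d\nu_x.
\end{equation}

A continuous function $G$ on $M$ has a unique median with respect to $\nu_x$, which we denote by $\med_xG$. Indeed, if $c<c'$ were both medians, then by connectedness $\{c<G<c'\}$ would be a nonempty open set of measure zero.

\begin{lemma}[Median Poincar\'e inequality]\label{lem:median}
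If $G$ is locally Lipschitz and $\med_xG=0$, then
\[
\int_MG^2\,d\nu_x\le2T\int_M|\nabla G|^2\,d\nu_x .
\]
\end{lemma}

\begin{proof}
Treating the positive and negative parts of $G$ separately, it suffices to consider $h\ge0$ with $\nu_x(h>0)\le1/2$. After truncating $h$ and multiplying by cutoff functions whose gradients tend uniformly to zero, we may assume that $h$ is Lipschitz with compact support.

Now $h^\circ$ vanishes on $(0,\infty)$. The function $h^\circ(z)-h^\circ(-z)$ is odd, so the Gaussian Poincar\'e inequality applied to it gives
\[
\int(h^\circ)^2\,d\gamma\le2T\int|(h^\circ)'|^2\,d\gamma.
\]
The lemma follows from \eqref{eq:PS}.
\end{proof}

The following rough estimate is needed only to verify the hypothesis of Theorem~\ref{thm:width}. Its constant will not appear in Theorem~\ref{thm:lifespan}.

\begin{lemma}\label{lem:drift}
If $T|\operatorname{Rm}|\le B$ on $M\times[0,T]$, then $\nu_x(B_{g_0}(x,\rho))\ge1/2$ for all $x\in M$, where $\rho=C(n,B)\sqrt T$.
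\end{lemma}

\begin{proof}
Rescale so that $T=1$, and put $\psi=(1+d_{g_t}(x,\cdot)^2)^{1/2}$. Laplacian comparison and distance distortion give $(\partial_t-\Delta)\psi\ge-C\psi$ in the sense of distributions. Thus $e^{Ct}\psi$ is a positive supersolution, and $\int\psi(\cdot,0)\,d\nu_x\le e^C\psi(x,1)=e^C$. Apply Markov's inequality.
\end{proof}

\section{Gaussian ranks and Fisher information}\label{sec:ranks}

Let $q=(q_1,\dots,q_N)$ be a probability vector with positive entries. Put $Q_0=0$ and $Q_b=q_1+\dots+q_b$. The \emph{Gaussian rank} of $b$ is
\[
F_b(q)=\frac1{q_b}\int_{Q_{b-1}}^{Q_b}\Phi^{-1}(s)\,ds=\frac{I(Q_{b-1})-I(Q_b)}{q_b}.
\]
It is a smooth function on the open simplex.

\begin{lemma}\label{lem:rank}
There is a nondecreasing function $\omega:(0,\infty)\to[0,1]$, independent of $N$, with $\omega(r)\to0$ as $r\to0$, such that
\begin{equation}\label{eq:rank-moments}
\sum_bq_bF_b=0,\qquad1-\omega\bigl(\max_bq_b\bigr)\le\sum_bq_bF_b^2\le1.
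\end{equation}
Moreover, along every smooth curve in the open simplex,
\begin{equation}\label{eq:rank-energy}
\sum_bq_b\dot F_b^2\le\sum_b\frac{\dot q_b^2}{q_b}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\Phi^{-1}\in L^2(0,1)$ has mean zero and norm one. The numbers $F_b$ are the values of its orthogonal projection onto the step functions of the partition $(Q_b)$. Let $\omega(r)$ be the supremum of the squared error of this projection over all partitions of mesh at most $r$. Since $C([0,1])$ is dense in $L^2(0,1)$, we have $\omega(r)\to0$. This proves \eqref{eq:rank-moments}.

Let $w$ be the piecewise linear function on $[0,1]$ with $w(Q_b)=\dot Q_b$. Then $w(0)=w(1)=0$ and $w'=\dot q_b/q_b$ on $(Q_{b-1},Q_b)$. The ratio $w/I$ is bounded because $I$ is concave. Differentiating $F_b=\int_0^1\Phi^{-1}(Q_{b-1}+\xi q_b)\,d\xi$ gives
\[
\dot F_b=\frac1{q_b}\int_{Q_{b-1}}^{Q_b}\frac wI\,ds.
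\]
By Jensen's inequality, $\sum_bq_b\dot F_b^2\le\int_0^1w^2/I^2$. Since $II''=-1$,
\[
(w')^2-\frac{w^2}{I^2}=\Bigl(w'-\frac{I'}{I}w\Bigr)^2+\Bigl(\frac{I'}{I}w^2\Bigr)'.
\]
The function $I'w^2/I$ is $O(s\sqrt{\log(1/s)})$ as $s\to0$, and similarly at $s=1$. Integrating, we obtain
\[
\int_0^1\frac{w^2}{I^2}\le\int_0^1(w')^2=\sum_b\frac{\dot q_b^2}{q_b}. \qedhere
\]
\end{proof}

We apply this to one coordinate at a time. Let $\mathcal A=\{1,\dots,N\}^k$, and let $(p_a)_{a\in\mathcal A}$ be smooth positive probability densities on $M$ with $\cF(p_a)<\infty$. Put
\[
p=N^{-k}\sum_ap_a,\qquad q_a=\frac{p_a}{N^kp},\qquad\langle h\rangle=\sum_aq_ah_a .
\]
For each $y\in M$, $q(y)$ is a probability distribution on $\mathcal A$, and $\langle\cdot\rangle$ is its expectation.

Let $q_a^i(y)$ be the conditional probability of $a_i$ given $a_1,\dots,a_{i-1}$ under $q(y)$. Let $F_a^i(y)$ be the Gaussian rank of $a_i$ in this conditional distribution. Define functions on $M$ by
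\[
\sigma_i^2=\bigl\langle(F^i)^2\bigr\rangle,\qquad J_i=\bigl\langle|\nabla\log q^i|^2\bigr\rangle .
\]

\begin{proposition}\label{prop:chain}
At every point of $M$,
\begin{equation}\label{eq:knothe}
\langle F^i\rangle=0,\qquad1-\omega\bigl(\max_aq_a^i\bigr)\le\sigma_i^2\le1,\qquad\bigl\langle|\nabla F^i|^2\bigr\rangle\le J_i .
\end{equation}
Moreover,
\begin{equation}\label{eq:chain}
N^{-k}\sum_a\cF(p_a)=\cF(p)+\sum_{i=1}^k\int_MJ_i\,p\,dg_0 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $a_1,\dots,a_{i-1}$ and apply Lemma~\ref{lem:rank} to the conditional distribution of $a_i$, using \eqref{eq:rank-energy} in each direction of an orthonormal frame. Averaging over $a_1,\dots,a_{i-1}$ gives \eqref{eq:knothe}.

Next, $p_a=N^kp\prod_iq_a^i$, so
\[
\nabla\log p_a=\nabla\log p+\sum_i\nabla\log q_a^i.
\]
The vector $\nabla\log q_a^i$ depends only on $a_1,\dots,a_i$. It has conditional mean zero given $a_1,\dots,a_{i-1}$, because conditional probabilities sum to one. The $k+1$ terms on the right are therefore orthogonal with respect to $\langle\cdot\rangle$, and
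\[
\sum_aq_a|\nabla\log p_a|^2=|\nabla\log p|^2+\sum_iJ_i.
\]
Add $R$ to both sides, multiply by $p$, and integrate.
\end{proof}

\section{Balanced mixtures and the width inequality}\label{sec:balance}

Assume the hypotheses of Theorem~\ref{thm:width}. By parabolic rescaling, we take $2T=1$ throughout this section.

Put $\eta_i=2\pi^2/d_i^2$, and let $\Theta_i$ solve
\[
\Theta_i'=\frac{\eta_i+\sin^2\Theta_i}{\sqrt{2(1+\eta_i)}},\qquad\Theta_i(0)=-\frac\pi2 .
\]
Since
\[
\sqrt{2(1+\eta_i)}\int_{-\pi/2}^{\pi/2}\frac{d\theta}{\eta_i+\sin^2\theta}=\pi\sqrt{\frac2{\eta_i}}=d_i,
\]
we have $\Theta_i(d_i)=\pi/2$. The Lipschitz function
\[
\theta_i(y)=\Theta_i\bigl(\min\{d(y,A_i^-),d_i\}\bigr)
\]
takes values in $[-\pi/2,\pi/2]$ and satisfies
\begin{equation}\label{eq:theta}
\theta_i=\pm\frac\pi2\ \text{ on }A_i^\pm,\qquad
\sqrt2\,|\nabla\theta_i|\le\frac{\eta_i+\sin^2\theta_i}{\sqrt{1+\eta_i}}\ \text{ a.e.}
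\end{equation}

Let $\mathcal P(X)$ be the space of probability measures on $X$ with the weak topology. For $\mu=(\mu_a)\in\mathcal P(X)^{\mathcal A}$, set
\[
p_a(y)=\int_XK_x(y)\,d\mu_a(x).
\]
These are smooth positive probability densities. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:convex}
\cF(p_a)\le\int_X\cF(K_x)\,d\mu_a(x)\le\sup_{x\in X}\cF(K_x).
\end{equation}
Form the ranks $F_a^i$ of Section~\ref{sec:ranks} from these densities, and define
\begin{equation}\label{eq:G}
G_a^i=F_a^i\cos\theta_i+\sqrt2\,\sin\theta_i .
\end{equation}
Each $G_a^i$ is locally Lipschitz on $M$ and depends on the whole family $\mu$. We call $\mu$ \emph{balanced} if
\[
\med_xG_a^i=0\qquad\text{for all }i,\text{ all }a\in\mathcal A,\text{ and }\mu_a\text{-a.e. }x.
\]
The next proposition is the only step of the proof that uses the essential family.

\begin{proposition}[Existence of balanced mixtures]\label{prop:balanced}
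For every $N$ there is a balanced $\mu\in\mathcal P(X)^{\mathcal A}$.
\end{proposition}

\begin{proof}
Define
\[
v_a(\mu,x)=\bigl(\med_xG_a^1,\dots,\med_xG_a^k\bigr)\in\R^k.
\]
We first check that $v_a$ is jointly continuous. Suppose $(\mu^{(j)},x_j)\to(\mu,x)$. The densities $p_a$ converge pointwise on $M$, and hence so do the functions $G_a^i$. Also $K_{x_j}\to K_x$ in $L^1$. Thus the corresponding laws of $G_a^i$ converge weakly. The limit law has a unique median, so the medians converge.

If $x\in X_i^\pm$, then $G_a^i=\pm\sqrt2$ on $A_i^\pm$, a set of $\nu_x$-measure at least $1/2$. Hence $\med_xG_a^i=\pm\sqrt2$. Since the family is essential, $v_a(\mu,\cdot)$ has a zero in $X$ for every $a$ and $\mu$. Therefore
\[
\Gamma(\mu)=\Bigl\{\mu'\in\mathcal P(X)^{\mathcal A}:\ \int_X|v_a(\mu,x)|\,d\mu_a'(x)=0\ \text{ for all }a\Bigr\}
\]
is nonempty. It is convex, and $\Gamma$ has closed graph because each $v_a$ is continuous on a compact space.

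The Kakutani--Fan--Glicksberg theorem \cite{Fan52,Gli52} says that a set-valued self-map of a nonempty compact convex subset of a locally convex Hausdorff space has a fixed point, provided it has closed graph and nonempty convex values. So there is $\mu\in\Gamma(\mu)$, and this $\mu$ is balanced.
\end{proof}

\begin{proposition}\label{prop:gain}
If $\mu$ is balanced, then for each $i$,
\begin{equation}\label{eq:gain}
(1+\eta_i)\int_MJ_i\,p\,dg_0\ge\int_M\sigma_i^2\,p\,dg_0-\eta_i .
\end{equation}
\end{proposition}

\begin{proof}
We drop the index $i$. Lemma~\ref{lem:median} applies to $G_a$ and $\nu_x$ for $\mu_a$-a.e.\ $x$. Integrating in $\mu_a$ gives $\int G_a^2p_a\,dg_0\le\int|\nabla G_a|^2p_a\,dg_0$. Averaging over $a$, we get
\begin{equation}\label{eq:averaged}
\int_M\langle G^2\rangle\,p\,dg_0\le\int_M\langle|\nabla G|^2\rangle\,p\,dg_0 .
\end{equation}
We estimate both integrands pointwise using \eqref{eq:knothe}. Since $\langle F\rangle=0$ and $\sigma^2\le1$,
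\begin{equation}\label{eq:lower}
\langle G^2\rangle=\sigma^2\cos^2\theta+2\sin^2\theta\ge\sigma^2+\sin^2\theta .
\end{equation}
Next,
\[
\nabla G_a=\cos\theta\,\nabla F_a+\bigl(\sqrt2\cos\theta-F_a\sin\theta\bigr)\nabla\theta,
\]
and the coefficient of $\nabla\theta$ has mean square $2\cos^2\theta+\sigma^2\sin^2\theta\le2$. Put $s=\eta+\sin^2\theta$, so that $\cos^2\theta+s=1+\eta$. Minkowski's inequality, \eqref{eq:theta} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:upper}
\begin{aligned}
\langle|\nabla G|^2\rangle
&\le\Bigl(\sqrt J\cos\theta+\frac s{\sqrt{1+\eta}}\Bigr)^2
\le(\cos^2\theta+s)\Bigl(J+\frac s{1+\eta}\Bigr)\\
&=(1+\eta)J+\eta+\sin^2\theta .
\end{aligned}
\end{equation}
Insert \eqref{eq:lower} and \eqref{eq:upper} into \eqref{eq:averaged}. The terms $\sin^2\theta$ cancel, leaving \eqref{eq:gain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
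Fix $\varepsilon>0$. The set $\{K_x:x\in X\}$ is compact in $L^1$, so there is a compact set $\Omega\subset M$ with $\nu_x(M\setminus\Omega)\le\varepsilon$ for all $x\in X$. Let
\[
C=\max\Bigl\{\frac{K_x(y)}{K_{x'}(y)}:\ x,x'\in X,\ y\in\Omega\Bigr\}.
\]
For any $N$ and any $\mu$, we have $p_a\le Cp_{a'}$ on $\Omega$ for all $a,a'$. It follows that $q_a^i\le C/N$ on $\Omega$.

Choose $N$ with $\omega(C/N)\le\varepsilon$, and then a balanced $\mu$. By \eqref{eq:knothe}, $\int\sigma_i^2p\,dg_0\ge1-2\varepsilon$. Combining \eqref{eq:convex}, \eqref{eq:chain} and \eqref{eq:gain}, we obtain
\begin{equation}\label{eq:mixture}
\sup_{x\in X}\cF(K_x)\ge\cF(p)+\sum_{i=1}^k\frac{1-\eta_i-2\varepsilon}{1+\eta_i}.
\end{equation}
Now $\cF(p)\ge\lambda(g_0)$ and
\[
\frac{1-\eta_i}{1+\eta_i}=1-\frac{4\pi^2}{d_i^2+2\pi^2}.
\]
Letting $\varepsilon\to0$ proves \eqref{eq:width-F} for $2T=1$, and hence for all $T$. Finally, \eqref{eq:width} follows from \eqref{eq:F-identity}.
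\end{proof}

\begin{remark}
The density $p$ in \eqref{eq:mixture} is a mixture of kernels based in $X$. In this local form the constant $4\pi^2$ is also sharp. On the static line, the least Fisher information of a mixture of unit Gaussians centered in an interval of length $d$ is $(4\pi^2+o(1))/d^2$ as $d\to\infty$, by a theorem of Bickel \cite{Bic81}.
\end{remark}

\section{Topological bounds on the lifespan}\label{sec:topology}

We first restate Theorem~\ref{thm:width} in terms of distances between the sets $X_i^\pm$ themselves.

\begin{corollary}\label{cor:large}
Let the flow be as in Theorem~\ref{thm:width}, and let $\rho$ be given by Lemma~\ref{lem:drift}. If a compact subset of $M$ has an essential family of $k$ pairs with $d_{g_0}(X_i^-,X_i^+)\ge D_i>2\rho$, then
\[
\frac n{2T}\ge\sup_{x\in M}\cF(K_x)\ge\lambda(g_0)+\frac k{2T}-\sum_{i=1}^k\frac{4\pi^2}{(D_i-2\rho)^2}.
\]
In particular, $2T\lambda(g_0)\le n-1$ if $M$ is noncompact.
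\end{corollary}

\begin{proof}
Take $A_i^\pm$ to be the $\rho$-neighborhood of $X_i^\pm$. For the last assertion, use the endpoints of arbitrarily long minimizing geodesics.
\end{proof}

We also need a fact about a covering $\pi:\widehat M\to M$. By the Cauchy--Schwarz inequality, summing a density over the fibers of $\pi$ does not increase $\cF$. The heat kernel of $M$ is such a sum of the heat kernel of $\widehat M$. Hence
\begin{equation}\label{eq:cover}
\lambda(M)\le\lambda(\widehat M),\qquad\cF(K_{\pi(x)})\le\cF(\widehat K_x).
\end{equation}

The next proposition, together with \eqref{eq:F-identity}, gives \eqref{eq:lifespan} on letting $\tau\uparrow T$.

\begin{proposition}\label{prop:S}
Under the hypotheses of Theorem~\ref{thm:lifespan}, let $\widetilde K$ be the heat kernel of the universal cover $\widetilde M$. Then, for $0<\tau<T$,
\begin{equation}\label{eq:S}
S(\tau):=\sup_{x\in\widetilde M}\cF\bigl(\widetilde K(x,\tau;\cdot,0)\bigr)\ge\lambda(g_0)+\frac k{2\tau}.
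\end{equation}
\end{proposition}

\begin{proof}
We work on the time interval $[0,\tau]$. In cases (a) and (b), by Corollary~\ref{cor:large} and \eqref{eq:cover}, it suffices to find essential families of $k$ pairs in $\widetilde M$ with all $D_i$ arbitrarily large.

\emph{Case} (a). Since $\widetilde M$ is noncompact, it contains arbitrarily long minimizing geodesics.

\emph{Case} (b). A finitely generated group quasi-isometric to a tree is virtually free \cite[Chapter~20]{DK18}. Thus $\widetilde M$ is not quasi-isometric to a tree. Manning's bottleneck criterion \cite[Theorem~4.6]{Man05} then provides, for every $L>0$, a unit speed minimizing geodesic $c:[-\ell,\ell]\to\widetilde M$ and a path $\beta$ which joins its endpoints and avoids $B(c(0),3L)$. In particular, $\ell\ge3L$.

Divide the loop formed by $c$ and $\beta$ into four consecutive arcs:
\[
X_2^-=c([-3L,-L]),\qquad X_1^-=c([-L,L]),\qquad X_2^+=c([L,3L]),
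\]
and the remaining arc $X_1^+$. The last of these avoids $B(c(0),3L)$, so opposite arcs are at distance at least $2L$. Since $\widetilde M$ is simply connected, the loop extends to a map of a square that sends the sides to these arcs. The arcs therefore form an essential family in the image of the square.

\emph{Case} (c). We add an auxiliary factor, following a familiar device in the theory of Lipschitz cohomology classes \cite{CGM93}. Let $\phi:M\to Y^m$ be the given map. After smoothing $\phi$ and rescaling $Y$, we may assume that it is $1$-Lipschitz. By Thom's realization theorem and Poincar\'e duality, there are closed connected oriented manifolds $Z^k$ and $W^{m-k}$, with smooth maps $\zeta:Z\to M$ and $\psi:W\to Y$, such that $\phi\circ\zeta$ and $\psi$ have nonzero intersection number.

Let $E=\psi^*TY$. Choose a Euclidean vector bundle $E'$ over $W$ of positive rank, and an isometric trivialization $E\oplus E'\cong W\times\R^l$. Let $\varpi:V\to W$ be the fiberwise one-point compactification of $E'$. Then $V$ is a closed manifold of dimension $l-k$. Set
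\[
P=\bigl\{(x,e,\xi):\ x\in M,\ e\in V,\ \xi\in E_{\varpi(e)},\ \exp\xi=\phi(x)\bigr\}.
\]
By the Cartan--Hadamard theorem, $P\to M\times V$ is a covering. On the open set $P^\circ$ where $e\in E'$, the map
\[
u:P^\circ\to\R^l,\qquad u(x,e,\xi)=(\xi,e),
\]
is proper.

Pulling $P^\circ$ back by $\zeta$ gives an oriented $l$-manifold $P_Z^\circ$, on which $u$ is again proper. Its zeros there correspond to the intersections of $\phi\circ\zeta$ with $\psi$. Its degree is thus the intersection number, up to sign. Replace $P$ by a connected component over which this degree is nonzero.

For $L>0$, let $X\subset P$ be the image of $\{|u|_\infty\le L\}\subset P_Z^\circ$, and put $X_i^\pm=X\cap\{u_i=\pm L\}$. These $l$ pairs form an essential family. Indeed, if $\pm v_i>0$ on $X_i^\pm$, then the linear homotopy from $u$ to the pullback of $v$ has no zero on $\{|u|_\infty=L\}$. Since the degree is nonzero, $v$ has a zero.

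Fix a metric $g_V$ on $V$, and give $P$ the lift of $g_0+\Lambda^2g_V$. Because $Y$ is nonpositively curved, the derivative of $u$ in the $M$-directions has norm at most $1$. On the compact set $\{|u|_\infty\le3L\}$, the same holds in the $V$-directions once $\Lambda$ is large. Along any path from $X_i^-$ to $X_i^+$, some coordinate of $u$ changes by at least $2L$ before the path ends or leaves this compact set. Hence $d(X_i^-,X_i^+)\ge L$.

For large $\Lambda$, the Ricci flow from $\Lambda^2g_V$ exists on $[0,\tau]$ with $|\operatorname{Rm}|\le1$. Thus Corollary~\ref{cor:large} applies to the lifted product flow on $P$, with $\rho$ independent of $\Lambda$ and $L$. The heat kernel of $\widetilde M\times\widetilde V$ is a product, and both $\cF$ and $\lambda$ are additive on products. Using \eqref{eq:cover}, and \eqref{eq:F-identity} on $\widetilde V$, we get for $L>2\rho$
\[
S(\tau)+\frac{l-k}{2\tau}\ge\lambda(g_0)+\Lambda^{-2}\lambda(g_V)+\frac l{2\tau}-\frac{4\pi^2l}{(L-2\rho)^2}.
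\]
Let $\Lambda\to\infty$, and then $L\to\infty$.
\end{proof}

For $k=n$ we obtain statements about a single metric. As explained in the introduction, they were known by other methods.

\begin{corollary}[Cube inequality and the Geroch conjecture]
Let $(M^n,g)$ be closed and connected. For every essential family of $n$ pairs in a compact subset of a connected covering of $M$,
\[
\lambda(g)\le4\pi^2\sum_{i=1}^nd_g(X_i^-,X_i^+)^{-2}.
\]
If $M$ is oriented and maps with nonzero degree to a closed oriented $n$-manifold of nonpositive sectional curvature, then $\lambda(g)\le0$. In particular, $M$ has no metric of positive scalar curvature.
\end{corollary}

\begin{proof}
Run the Ricci flow from $g$ for a short time $T$. Apply Corollary~\ref{cor:large} with $k=n$ on the covering, and use \eqref{eq:cover}. As $T\to0$, Lemma~\ref{lem:drift} gives $\rho\to0$, which proves the first claim. The second is \eqref{eq:lifespan} with $k=n$.
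\end{proof}

The first assertion is the spectral form of Gromov's cube inequality \cite{Gro23}. By Lohkamp's compactification \cite{Loh99}, the second implies that complete asymptotically flat manifolds of nonnegative scalar curvature have nonnegative mass, in every dimension $n\ge3$.

\section{Rigidity}\label{sec:rigidity}

\begin{proof}[Proof of the equality statement in Theorem~\ref{thm:lifespan}]
If the universal cover has the stated form, then $R\equiv(n-k)/(2T)$ and equality holds. Conversely, suppose that $2T\lambda(g_0)=n-k$.

We first show that $\widetilde M$ is a gradient shrinking soliton. By Proposition~\ref{prop:S}, there are $\tau_j\uparrow T$ and $x_j\in\widetilde M$ such that $K_j=\widetilde K(x_j,\tau_j;\cdot,\cdot)$ satisfies
\[
\frac n{2\tau_j}-\cF(K_j(\cdot,0))\to0.
\]
By \eqref{eq:F-identity},
\begin{equation}\label{eq:defect}
\int_0^{T/2}\int_{\widetilde M}\Bigl|\Ric-\nabla^2\log K_j-\frac{g_t}{2(\tau_j-t)}\Bigr|^2K_j\,dg_t\,dt\to0 .
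\end{equation}
At time $T/2$, some ball of radius $C(n)\sqrt T$ carries at least half the mass of $K_j$. This is Bamler's concentration estimate around $H_n$-centers \cite[Section~3]{Bam20}, which holds for complete flows of bounded curvature \cite{CMZ21}. After applying deck transformations, we may assume that these balls lie in a fixed compact set.

Each $K_j$ has unit mass at all times before $\tau_j$. By interior parabolic estimates, a subsequence converges locally smoothly on $\widetilde M\times[0,T/2]$ to a nonnegative solution $K_\infty$ of the conjugate heat equation. The limit does not vanish identically at time $T/2$, so it is positive at earlier times. By \eqref{eq:defect} and continuity, $f=-\log K_\infty(\cdot,0)$ satisfies
\begin{equation}\label{eq:soliton}
\Ric+\nabla^2f=\frac{g_0}{2T},\qquad\int_{\widetilde M}e^{-f}\,dg_0\le1.
\end{equation}

Write the de Rham decomposition as $(\widetilde M,g_0)=\Sigma\times\R^r$, where $\Sigma$ has no Euclidean factor. By \eqref{eq:soliton}, $f=f_\Sigma+|z-z_0|^2/(4T)$, where $f_\Sigma$ is a soliton potential on $\Sigma$ and $e^{-f_\Sigma}$ is integrable.

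Deck transformations preserve the splitting and act cocompactly on $\Sigma$. For any isometry $\alpha$ of $\Sigma$, the function $f_\Sigma\circ\alpha-f_\Sigma$ has zero Hessian. It is constant because $\Sigma$ has no Euclidean factor, and the constant is zero because $e^{-f_\Sigma}$ is integrable. Hence $f_\Sigma$ is bounded and $\Sigma$ has finite volume. Since $\Sigma$ has bounded geometry, it is compact.

It follows that $\pi_1(M)$ acts properly and cocompactly by isometries on $\R^r$. By Bieberbach's theorem, it is virtually $\mathbb Z^r$. Each of the hypotheses (a)--(c) now forces $r\ge k$. This is immediate for (a) and (b). In case (c) the target is aspherical, so the map factors up to homotopy through the classifying space of $\pi_1(M)$, whose rational homology vanishes above degree $r$.

Finally, use \eqref{eq:cover}, test $\lambda(\Sigma)$ on the constant density, and integrate the trace of the soliton equation on $\Sigma$:
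\[
n-k=2T\lambda(g_0)\le2T\lambda(\widetilde M)=2T\lambda(\Sigma)\le\frac{2T}{\operatorname{Vol}(\Sigma)}\int_\Sigma R=n-r .
\]
Thus $r=k$, and the constant density attains $\lambda(\Sigma)$. So $R$ is constant on $\Sigma$, and $\Delta f_\Sigma=0$. Therefore $f_\Sigma$ is constant and $\Ric_\Sigma=g_\Sigma/(2T)$.
\end{proof}

\begin{remark}
It is natural to ask whether \eqref{eq:lifespan} holds with $k$ equal to the macroscopic dimension of $\widetilde M$, for an arbitrary fundamental group. The proof above requires an essential family, and we do not prove this more general statement.
\end{remark}

\end{document}
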